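\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newcommand{\se}{\mathsf e}\newcommand{\sff}{\mathsf f}\newcommand{\sk}{\mathsf k}
\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\bj}{\mathbf j}\newcommand{\one}{\mathbf 1}\newcommand{\ii}{\mathrm i}

\title[Open TASEP at the relaxation time scale]{Reflection pairings and the current of the open TASEP at the relaxation time scale}
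\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the distribution of the number of particles that have entered the totally asymmetric simple exclusion process on a segment with two reservoirs, started from the empty configuration. For $N$ sites and times of order $N^{3/2}$ we prove that the rescaled distribution converges. The limit is a contour integral of Fredholm determinants, depending on time and on two boundary parameters. It is the one-point law, at the boundary, of the KPZ fixed point on an interval. We also treat the stationary process with entry rate one.

The proof transports coideal-invariant covectors along isomorphisms between tensor products of evaluation modules, following Gavrilova and Korotkikh. This gives a commutative algebra on which the required matrix element is a residue, so that no eigenvector has to be computed.
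\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The fluctuations of the current in the totally asymmetric simple exclusion process (TASEP) are known exactly in three geometries. On the line they are given by the Tracy--Widom GUE law for step initial data \cite{Joh00}. On the half-line one finds the GSE and GOE laws and a crossover between them \cite{BR01}, \cite{BBCS18}. On a ring of size $N$ a new family of laws appears at the \emph{relaxation time scale} $t\asymp N^{3/2}$. It was found by Prolhac \cite{Pro16} and by Baik and Liu \cite{BL18}, and it has led to the periodic KPZ fixed point \cite{BLL26}.

This work concerns the fourth geometry, a segment with two reservoirs. In the \emph{open TASEP} each of the sites $1,\dots,N$ holds at most one particle. Particles jump one step to the right at rate $1$ and enter at site $1$ at rate $\alpha$, provided that the target site is empty. They leave from site $N$ at rate $\beta$. We write $J_t$ for the number of particles that have entered by time $t$.

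Much is known about this model at infinite time. The stationary measure was found in \cite{DEHP93}, and the large-time cumulants of $J_t$ were derived in \cite{LM11}, \cite{LP14}. The spectrum has been studied by the Bethe ansatz \cite{dGE05}, \cite{CN18}, \cite{GP20}, \cite{GP21}. Less is known at times of order $N^{3/2}$. Prolhac \cite{Pro24} obtained the leading late-time correction in the maximal current phase, with explicit expressions that rest partly on numerical conjectures. For the related open KPZ equation there are variance bounds \cite{CDZ25}. The limiting distribution itself, which is a one-point law of the KPZ fixed point on an interval, is listed as unknown in \cite[Section 1.1]{BLD25}. To our knowledge it has not been found for any initial condition or any observation point. The difficulty is that the number of particles is not conserved. The determinantal Bethe eigenfunctions used on the ring are therefore unavailable, and the eigenvalues alone do not determine the distribution.

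We find this distribution at the entry boundary. Our starting point is an idea that Gavrilova and Korotkikh \cite{GK26} used to prove Littlewood identities. On a tensor product of two evaluation modules of arbitrary spin, a product of two boundary covectors with alternating parameters is characterized by invariance under a coideal subalgebra. It can therefore be followed through the isomorphisms of \cite{Kor24} that permute the parameters of the modules, and it turns into a reflection matrix, viewed as a pairing.

We apply this at both ends of a row of vertices and treat the spin as a variable. The resulting row operators are those of Lazarescu and Pasquier \cite{LP14}, who also derived the Wronskian relation of Proposition \ref{wronskian}. The pairing gives short proofs of the relations that we need. They produce a commutative algebra that contains the generator of the process. The main new step identifies the matrix element that computes the law of $J_t$ with a residue on this algebra.

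We do not treat other observation points or joint laws, and we do not construct the limiting Markov process.

\subsection{An exact formula}
Let $N\geq1$ and $\alpha,\beta\in(0,\infty)\setminus\{\frac12\}$. Put $p_*(w)=(w-1)^N(w-\alpha)(w-\beta)$ and consider the equation
\begin{equation}\label{bethe}
p_*(w)\,p_*(1-w)=z\,(1-2w)^2 .
\end{equation}
For all but finitely many $z$ it has $2N+4$ simple roots, which form $N+2$ pairs $\{w,1-w\}$. We call a set $W=\{w_1,\dots,w_{N+2}\}$ \emph{admissible} if it contains one root from each pair and
$$\prod_j(2w_j-1)=(2\alpha-1)(2\beta-1).$$
By \eqref{bethe} at $w=\frac12$, this equality always holds up to a sign. Hence there are $2^{N+1}$ admissible sets. Define
\begin{equation}\label{symm}
\begin{gathered}
\cE=\tfrac12\Big(\sum_jw_j-N-\alpha-\beta\Big),\qquad \gamma=\frac{1}{\alpha\beta}\prod_jw_j,\\
\Pi=\prod_j(w_j+\beta-1),\qquad \Delta=\prod_{i<j}(w_i+w_j-1).
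\end{gathered}
\end{equation}
Up to a change of variables, the description of the spectrum by \eqref{bethe}, $\cE$ and $\gamma$ is that of \cite{CN18}, \cite{GP21}.

\begin{theoremAlph}[proved in Section \ref{sec:res}]\label{A}
Start the open TASEP from the empty configuration. For all $t\geq0$ and $k\in\Z$,
$$
\PP(J_t\geq k)=\oint\Sigma_k(z)\frac{dz}{2\pi\ii z},\qquad
\Sigma_k(z)=\frac{\alpha^N}{2\beta-1}\sum_{W\ \mathrm{admissible}}\frac{e^{t\cE}\,\gamma^{N-k}\,\Pi}{\Delta}.
$$
The contour is any circle centered at $0$ on which the roots of \eqref{bethe} are simple.
\end{theoremAlph}

For example, if $N=\alpha=\beta=1$, then $\gamma=\Pi=(1+\cE)^2$, $z=\cE(1+\cE)^3$ and $\Delta=dz/d\cE$. The formula becomes the integral of $e^{t\cE}(1+\cE)^{1-2k}\frac{d\cE}{2\pi\ii\cE}$ over a large circle. This is the probability that a Poisson variable of mean $t$ is at least $2k-1$, as it should be.

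\subsection{The relaxation time limit}\label{sec:introlimit}
Let $N\to\infty$ with $\alpha,\beta\in(0,1]$ and
\begin{equation}\label{scaling}
u_N:=\sqrt N(2\alpha-1)\to u,\qquad v_N:=\sqrt N(2\beta-1)\to v,\qquad \frac{t}{2N^{3/2}}\to\tau\in(0,\infty).
\end{equation}
Here $u,v\in(-\infty,+\infty]$. The maximal current phase corresponds to $u=v=+\infty$, and finite $u,v$ describe a window around the triple point. The rescaled height of the interface at the left end is
$$\chi_N=\frac{t-4J_t}{2\sqrt N}.$$

Assume first that $u,v\neq0$. For $s\in\R$ and small $z\neq0$ define
\begin{equation}\label{defs}
\begin{gathered}
\Psi(\xi)=\frac{\xi^2e^{\xi^2}}{(1-\xi^2/u^2)(1-\xi^2/v^2)},\qquad \Phi(\xi)=e^{\tau\xi^3/3-s\xi},\\
g(m)=\int_\R e^{\ii mr}\log\big(1-z\Psi(\ii r)\big)\frac{dr}{2\pi},\qquad Q(\xi)=\exp\int_0^\infty e^{-m\xi}g(m)\,dm,\\
\cB=\frac12\int_0^\infty m\,g(m)^2\,dm .
\end{gathered}
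\end{equation}
On the discrete set $R=\{\xi:\ z\Psi(\xi)=1,\ \operatorname{Re}\xi>0\}$ consider the kernel
\begin{equation}\label{kernel}
\cK(\xi,\xi')=\frac{b(\xi)}{\xi+\xi'},\qquad
b(\xi)=\Phi(\xi)\,Q(\xi)^2\,\frac{\Psi(\xi)}{\Psi'(\xi)}\cdot\frac{|u|+\xi}{|u|-\xi}\cdot\frac{|v|+\xi}{|v|-\xi}\cdot\frac{v-\xi}{v+\xi}.
\end{equation}
Let $C_u=1$ if $u>0$ and $C_v=1$ if $v>0$, and otherwise let
\begin{equation}\label{CuCv}
C_u=\Phi(u),\qquad C_v=\frac{z\,\Phi(v)\,e^{v^2}}{4\big(|u|^{-1}+|v|^{-1}\big)^2Q(|v|)^2}.
\end{equation}
Finally, put
$$
\cD(z)=e^{\frac s2g(0)-\frac\tau2g''(0)+\cB}\ \frac{C_uC_v}{Q(|u|)}\cdot\frac{\det(1+\cK)+\operatorname{sgn}(uv)\det(1-\cK)}{2}.
$$
Infinite values of $u,v$ are understood as limits. In particular $Q(\infty)=1$.

\begin{theoremAlph}[proved in Sections \ref{sec:limit} and \ref{sec:tails}]\label{B}
Start from the empty configuration and assume \eqref{scaling}. Then $\chi_N$ converges in distribution to a real random variable. If $u,v\neq0$, its distribution function is
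$$F_{u,v}(s;\tau)=\oint\cD(z)\frac{dz}{2\pi\ii z},$$
where the contour is any sufficiently small circle around $0$. If $u=0$ or $v=0$, the limit is the weak limit of these laws.
\end{theoremAlph}

\begin{theoremAlph}[proved in Section \ref{sec:stat}]\label{Cthm}
Let $\alpha=1$, so that $u=+\infty$, and assume \eqref{scaling} with $v\in(0,+\infty]$. Start from the stationary measure. Then $\chi_N$ converges in distribution, and the limit has distribution function
$$\frac2\mu\,\frac{\partial}{\partial s}\oint\cD(z)\frac{dz}{2\pi\ii z^2},\qquad \mu=\int_\R|\Psi(\ii r)|\frac{dr}{2\pi}.$$
\end{theoremAlph}

Up to a constant factor, $\Psi$ is the function that governs the spectral gaps in \cite{GP21} and the large-time cumulants in \cite{BLD25}. The passage from Theorem \ref{A} to a Fredholm determinant is modelled on the analysis of the ring in \cite{BL18}.

\subsection{Layout of the text}
Section \ref{sec:pairing} constructs the reflection pairing and derives two relations for row operators. Section \ref{sec:family} turns them into a commuting family for the open TASEP. Section \ref{sec:res} proves the exact formula, and Section \ref{sec:limit} computes its limit. Section \ref{sec:tails} shows that no mass escapes in the limit and treats the stationary case.

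\subsection{Notation}
We write $(x;q)_n=\prod_{i=0}^{n-1}(1-xq^i)$ and $[\lambda,x]_n=\prod_{i=0}^{n-1}(\lambda-xq^i)$, with $0^0=1$. For a kernel $\cK$ on a countable set, $\det(1\pm\cK)$ means the sum of $(\pm1)^{|S|}\det(\cK|_{S\times S})$ over finite subsets $S$. Throughout,
$$a=\beta^{-1}-1,\qquad c=\alpha^{-1}-1,\qquad \varphi(x)=(1-ax)(1-cx).$$

\section{Evaluation modules and the reflection pairing}\label{sec:pairing}

This section adapts the construction of \cite[Section 3]{GK26} to a row with two boundaries. We use a different normalization and give full proofs. The parameters are indeterminates until stated otherwise.

\subsection{Isomorphisms of tensor products}
Let $V(x,y)$ have the basis $|n\rangle$, $n\geq0$, with operators
$$\sk|n\rangle=q^n|n\rangle,\qquad \se|n\rangle=(1-xyq^n)|n+1\rangle,\qquad \sff|n\rangle=(1-q^n)|n-1\rangle .$$
We collect them in the matrix of higher spin six-vertex weights
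$$L(\zeta)=\begin{pmatrix}1+\zeta x\sk&\zeta\se\\ \sff&\zeta+y\sk\end{pmatrix},$$
whose rows and columns are indexed by $0,1$. On $V(x_1,y_1)\otimes V(x_2,y_2)$ we use the product $L^{(1)}(\zeta)L^{(2)}(\zeta)$. The non-constant coefficients of its entries, as polynomials in $\zeta$, are
\begin{equation}\label{coeffs}
\begin{array}{llll}
\se_1+x_1\sk_1\se_2,\quad&\sff_1+y_1\sk_1\sff_2,\quad&x_1x_2\sk_1\sk_2,\quad&x_1\sk_1+x_2\sk_2+\se_1\sff_2,\\
\se_2+y_2\se_1\sk_2,&\sff_2+x_2\sff_1\sk_2,&y_1y_2\sk_1\sk_2,&y_1\sk_1+y_2\sk_2+\sff_1\se_2 .
\end{array}
\end{equation}
By an \emph{isomorphism} of two such tensor products we mean a linear bijection that intertwines these operators, preserves the degree $i+j$ of $|i,j\rangle$, and fixes $|0,0\rangle$. The next statement is a form of \cite[Theorem 3.1]{Kor24}. We prove it by Derkachov's factorization method \cite{Der07}.

\begin{proposition}\label{swap}
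$V(x_1,y_1)\otimes V(x_2,y_2)$ is isomorphic to $V(x_1,y_2)\otimes V(x_2,y_1)$ and to $V(x_2,y_1)\otimes V(x_1,y_2)$.
\end{proposition}

\begin{proof}
Identify $\frac{(x_2y_2;q)_j}{(q;q)_j}|i,j\rangle$ with the monomial $X_1^iX_2^j$. Then $\sk_i$ replaces $X_i$ by $qX_i$ and, modulo negative powers of $X_2$,
$$\se_1=X_1(1-x_1y_1\sk_1),\quad \sff_1=X_1^{-1}(1-\sk_1),\quad \se_2=(1-\sk_2)X_2,\quad \sff_2=(1-x_2y_2\sk_2)X_2^{-1}.$$
Let these operators act on $\bigoplus_{d\in\Z}X_2^d\,\mathbb F((X))$, where $X=X_1/X_2$ and $\mathbb F$ is the ground field. There we have
\begin{align*}
L^{(1)}&=\begin{pmatrix}1&\zeta x_1\\X_1^{-1}&-X_1^{-1}\end{pmatrix}\begin{pmatrix}1&0\\0&\sk_1\end{pmatrix}\begin{pmatrix}1&\zeta X_1\\1&-y_1X_1/q\end{pmatrix},\\
L^{(2)}&=\begin{pmatrix}1&\zeta\\X_2^{-1}&-y_2X_2^{-1}/q\end{pmatrix}\begin{pmatrix}1&0\\0&\sk_2\end{pmatrix}\begin{pmatrix}1&\zeta X_2\\x_2&-X_2\end{pmatrix}.
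\end{align*}
The two outer factors of $L^{(1)}L^{(2)}$ consist of multiplication operators and do not involve $y_1,y_2$. The four inner factors multiply to
$$\begin{pmatrix}1+\zeta X&\zeta(1-y_2X/q)\sk_2\\(1-y_1X)\sk_1&(\zeta+y_1y_2X/q)\sk_1\sk_2\end{pmatrix}.$$
The series $\Gamma(X)=(y_2X;q)_\infty/(y_1X;q)_\infty$ satisfies $(1-y_1X)\Gamma(X)=(1-y_2X)\Gamma(qX)$. Hence conjugation by $\Gamma(X)$ exchanges $y_1$ and $y_2$ in this matrix. Multiplication by $\Gamma^{\pm1}$ and the operators $\se_i,\sff_i,\sk_i$ preserve the space of series without negative powers of $X_1$. They also preserve its subspace of series with only negative powers of $X_2$. Passing to the quotient gives the first isomorphism.

The flip $|i,j\rangle\mapsto|j,i\rangle$ onto $V(y_2,x_2)\otimes V(y_1,x_1)$ exchanges the two rows of \eqref{coeffs}. Conjugating the first isomorphism by the flip gives the second.
\end{proof}

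\subsection{Invariant covectors}
On $V(x,x)$ define the formal covector and vector
$$\langle\omega_x^{\kappa,\lambda}|=\sum_{n\geq0}\frac{[\lambda,\kappa x]_n}{(x^2;q)_n}\langle n|,\qquad |\omega_x^{\kappa,\lambda}\rangle=\sum_{n\geq0}\frac{[\lambda,\kappa x]_n}{(q;q)_n}|n\rangle .$$
They are annihilated by $\se+\kappa x\sk-\lambda$ and by $\sff+\kappa x\sk-\lambda$, respectively. The covector is the Al-Salam--Chihara covector of \cite{GK26} with one of its parameters set to zero. Put
\begin{align*}
K^{\kappa,\lambda}(i,j)&=\frac{(xy;q)_{i+j}}{(x^2;q)_{i+j}}\,\frac{[\lambda,\kappa x]_i\,[\kappa,\lambda x]_j}{(xy;q)_i\,(xy;q)_j},&
\bar K^{\kappa,\lambda}(i,j)&=\frac{(xy;q)_{i+j}}{(y^2;q)_{i+j}}\,\frac{[\lambda,\kappa y]_i\,[\kappa,\lambda y]_j}{(q;q)_i\,(q;q)_j}.
\end{align*}

\begin{proposition}\label{pairing}
The isomorphism $V(x,x)\otimes V(y,y)\cong V(x,y)\otimes V(y,x)$ takes $\langle\omega_x^{\kappa,\lambda}|\otimes\langle\omega_y^{\lambda,\kappa}|$ to $\sum K^{\kappa,\lambda}(i,j)\langle i,j|$, and $|\omega_x^{\kappa,\lambda}\rangle\otimes|\omega_y^{\lambda,\kappa}\rangle$ to $\sum\bar K^{\kappa,\lambda}(i,j)|i,j\rangle$. The isomorphism $V(y,y)\otimes V(x,x)\cong V(x,y)\otimes V(y,x)$ takes $\omega_y^{\kappa,\lambda}\otimes\omega_x^{\lambda,\kappa}$ to the same covector and the same vector.
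\end{proposition}

\begin{proof}
By \eqref{coeffs}, isomorphisms intertwine the operators
$$B_0=\se_1+x_1\sk_1\se_2+\lambda(x_1x_2\sk_1\sk_2-1),\qquad B_1=\se_2+y_2\se_1\sk_2+\kappa(x_1x_2\sk_1\sk_2-1).$$
On $V(x,x)\otimes V(y,y)$ put $b_1=\se_1+\kappa x\sk_1-\lambda$ and $b_2=\se_2+\lambda y\sk_2-\kappa$. Then $B_0=b_1+b_2\,x\sk_1$ and $B_1=b_1\,y\sk_2+b_2$, so both annihilate the product covector. The same holds with $x$ and $y$ exchanged.

Now let a covector on $V(x,y)\otimes V(y,x)$ with coordinates $K(i,j)$ be annihilated by $B_0$ and $B_1$. Evaluating on $|i,j\rangle$ and solving the two linear equations gives
\begin{align*}
(1-x^2q^{i+j})(1-xyq^i)K(i+1,j)&=(\lambda-\kappa xq^i)(1-xyq^{i+j})K(i,j),\\
(1-x^2q^{i+j})(1-xyq^j)K(i,j+1)&=(\kappa-\lambda xq^j)(1-xyq^{i+j})K(i,j).
\end{align*}
Together with $K(0,0)=1$ this forces $K=K^{\kappa,\lambda}$. For the vectors, replace the first column of \eqref{coeffs} by the second in $B_0$ and $B_1$. One gets the same recurrences with $x$ and $y$ exchanged, and with $1-q^{i+1}$, $1-q^{j+1}$ in place of $1-xyq^i$, $1-xyq^j$.
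\end{proof}

\subsection{Row operators}
For $\sigma,\sigma'\in\{0,1\}^N$ let $\mathbb L_{\sigma\sigma'}=L_{\sigma_1\sigma_1'}(1)\cdots L_{\sigma_N\sigma_N'}(1)$, and let $\eta^{\deg}$ multiply $|n\rangle$ by $\eta^n$. Define two $2^N\times2^N$ matrices of formal power series in $\eta$:
$$U(x)_{\sigma\sigma'}=\langle\omega_x^{1,c}|\,\eta^{\deg}\,\mathbb L_{\sigma\sigma'}\,|\omega_x^{1,a}\rangle,\qquad T(x)_{\sigma\sigma'}=\langle\omega_x^{c,1}|\,\eta^{\deg}\,\mathbb L_{\sigma\sigma'}\,|\omega_x^{a,1}\rangle .$$
The coefficient of each power of $\eta$ is a finite sum. The product $U(x)T(y)$ is a matrix element of the same form on $V(x,x)\otimes V(y,y)$, with $L$ replaced by $L^{(1)}L^{(2)}$. Proposition \ref{pairing} therefore gives the \emph{exchange relation}
\begin{equation}\label{exchange}
U(x)T(y)=\sum_{i,j,i',j'}\eta^{i+j}K^{1,c}(i,j)\,\langle i,j|\mathbb L|i',j'\rangle\,\bar K^{1,a}(i',j')=U(y)T(x),
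\end{equation}
where the middle expression is computed in $V(x,y)\otimes V(y,x)$. All three expressions are regular at $q=0$. \emph{From now on $q=0$.}

\begin{proposition}\label{wronskian}
We have
$$U(x)T(1/x)=(1+x)^N(1+1/x)^N+\eta^2\,\frac{\varphi(x)\varphi(1/x)}{(1-x^2)(1-x^{-2})}\,U(0)T(0).$$
\end{proposition}

\begin{proof}
Let $\epsilon=1-xy$ tend to $0$ in \eqref{exchange}, for each power of $\eta$ separately. The factor $K(i,j)$ is $O(\epsilon^{-1})$ if $i,j\geq1$ and $O(1)$ otherwise. The factor $\bar K(i',j')$ is $O(\epsilon)$ unless $i'=j'=0$. Since $\se|0\rangle=\epsilon|1\rangle$, the matrix element of $\mathbb L$ has one factor $\epsilon$ if $i'=0<i$ and another if $j'=0<j$. So a term survives only if all four indices are zero or all four are positive.

In the first case $L^{(1)}L^{(2)}$ acts on $|0,0\rangle$ as the scalar matrix $(1+x)(1+y)$, which gives the first summand. In the second case
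$$K^{1,c}(i,j)\,\bar K^{1,a}(i',j')=\frac{(c-x)(1-cx)(a-y)(1-ay)}{(1-x^2)(1-y^2)}\,c^{i-1}a^{i'-1},$$
and the numerator equals $\varphi(x)\varphi(y)$ when $xy=1$. Moreover, when $xy=1$ the map $|n\rangle\mapsto|n-1\rangle$ identifies the quotient of each tensor factor by $|0\rangle$ with $V(0,0)$. These terms thus add up to the second summand.
\end{proof}

\section{A commuting family for the open TASEP}\label{sec:family}

We now extract from $T(x)$ a matrix polynomial whose coefficients commute, include the generator, and move only a bounded number of particles.

\subsection{Current vectors}
Operators act on the space over $\C((\eta))$ with basis $|\sigma\rangle$, $\sigma\in\{0,1\}^N$. We write $\gamma=\eta^{-1}$; Theorem \ref{family} will reconcile this with \eqref{symm}. A \emph{current vector} is $\bj=(j_0,\dots,j_N)\in\Z^{N+1}$ such that $\sigma_i:=j_{i-1}-j_i\in\{0,1\}$ for all $i$. Here $j_i$ counts the jumps from site $i$ to site $i+1$, and $j_0$ counts the entries. The coordinatewise maximum of two current vectors is a current vector. We put $|\bj\rangle=\gamma^{j_0}|\sigma\rangle$ and write $1_S$ for the indicator vector of $S\subset\{0,\dots,N\}$.

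Let $\rho_0=\alpha$, $\rho_N=\beta$ and $\rho_i=1$ otherwise. The generator is
$$M|\bj\rangle=\sum_i\rho_i\big(|\bj+1_{\{i\}}\rangle-|\bj\rangle\big),$$
where the sum is over those $i$ for which $\bj+1_{\{i\}}$ is a current vector. Let $\varnothing$ and $\bullet$ be the empty and the full configuration, and let $\langle\one|=\sum_\sigma\langle\sigma|$. From the empty configuration we have $\EE\gamma^{J_t}=\langle\one|e^{tM}|\varnothing\rangle$.

On $V(x,x)$ the element $\langle n|L_{\sigma_i\sigma_i'}(1)|n'\rangle$ vanishes unless $n'-n=\sigma_i-\sigma_i'$. In that case it equals $1+x$ if $(n,n')=(0,0)$, it equals $1-x^2$ if $(n,n')=(1,0)$, and it equals $1$ otherwise. Multiplying these weights along a row, we get
\begin{equation}\label{Tx}
\begin{gathered}
(1-x^2)T(x)|\bj\rangle=\sum_{\bj'\leq\bj}\mathrm{wt}_x\big(\{i:j_i'=j_i\}\big)\,|\bj'\rangle,\\
\mathrm{wt}_x(S)=(1+x)^{|S|}(1-x)^{r(S)}(1-cx)^{[0\notin S]}(1-ax)^{[N\notin S]} .
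\end{gathered}
\end{equation}
Here $r(S)$ is the number of maximal intervals in $S$, and the bracketed exponents are indicators. The degree of $\mathrm{wt}_x(S)$ is at most $N+2$. In particular $T(0)|\bj\rangle=\sum_{\bj'\leq\bj}|\bj'\rangle$. The operator $U(0)$ is the same sum with weights $c^{j_0-j_0'}a^{j_N-j_N'}$. Both matrices are unitriangular at $\eta=0$, so $\Theta:=U(0)T(0)$ is invertible.

\begin{lemma}\label{local}
Define $P(x)$ by $(1-x^2)T(x)=\eta\,T(0)P(x)$. Then
$$P(x)|\bj\rangle=\sum_SP_{\bj,S}(x)\,|\bj+1_S\rangle,$$
where $P_{\bj,S}\in\C[x]$ has degree at most $N+2$ and is divisible by $(1+x)^{|S|}$. Moreover,
$$P(0)=\gamma,\qquad P(1)=\varphi(1),\qquad P(x)=\varphi(x)\big(1+2(1+x)M\big)+O\big((1+x)^2\big).$$
\end{lemma}

\begin{proof}
Fix $\bj$ and consider only sets $S$ for which $\bj+1_S$ is a current vector. Define $P_{\bj,S}$ by downward induction from $\sum_{S'\supseteq S}P_{\bj,S'}=\mathrm{wt}_x(S)$. The degree bound and the divisibility follow by the same induction.

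The vector $|\bj'\rangle$ occurs in $\eta T(0)|\bj+1_{S'}\rangle$ exactly when $\bj'\leq\bj$ and $S'$ contains $S=\{i:j'_i=j_i\}$. This $S$ is one of our sets, because $\bj+1_S=\max(\bj,\bj'+(1,\dots,1))$. Comparing with \eqref{Tx} proves the formula for $P(x)$.

The value $P(0)$ is clear. The value $P(1)$ follows because $\mathrm{wt}_1(S)=0$ for $S\neq\emptyset$. Modulo $(1+x)^2$ only sets with $|S|\leq1$ contribute. We have $P_{\bj,\{i\}}\equiv\mathrm{wt}_x(\{i\})\equiv2(1+x)\varphi(x)\rho_i$ and $P_{\bj,\emptyset}\equiv\varphi(x)-\sum_iP_{\bj,\{i\}}$, which gives the last claim.
\end{proof}

\subsection{Relations}
Put
$$p(w)=\alpha\beta\,(w-1)^{N+2}\,P\Big(\frac w{1-w}\Big),\qquad Z=(\alpha\beta\gamma)^2\,\Theta^{-1}.$$
Replacing $P$ by $\varphi$ in the first formula gives $p_*(w)$. We say that an operator \emph{makes at most $m$ jumps} if it sends each $|\bj\rangle$ to a complex linear combination of vectors $|\bj'\rangle$ with $\bj'\geq\bj$ and $\sum_i(j_i'-j_i)\leq m$.

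\begin{theorem}\label{family}
The matrix $p(w)$ is a monic polynomial of degree $N+2$ with commuting coefficients. The coefficient of $(w-\frac12)^{N+2-m}$ makes at most $m$ jumps. We have
$$p(0)=(-1)^N\alpha\beta\gamma,\qquad p(\tfrac12)=p_*(\tfrac12),\qquad p(w)=p_*(w)\big(1-2M/w+O(w^{-2})\big)\ \text{ as }w\to\infty,$$
\begin{equation}\label{opbethe}
p(w)p(1-w)=p_*(w)p_*(1-w)-(1-2w)^2Z .
\end{equation}
\end{theorem}

\begin{proof}
For $x=w/(1-w)$ we have $1+x=1/(1-w)$. So all claims except commutativity and \eqref{opbethe} restate Lemma \ref{local}. By \eqref{exchange},
\begin{equation}\label{UT0}
(1-x^2)U(x)T(0)=(1-x^2)U(0)T(x)=\eta\,\Theta P(x).
\end{equation}
Hence $(1-x^2)(1-y^2)U(x)T(y)=\eta^2\Theta P(x)P(y)$. The left side is symmetric in $x,y$, so $P(x)$ and $P(y)$ commute. Proposition \ref{wronskian} now reads
$$P(x)P(1/x)=\varphi(x)\varphi(1/x)+(1-x)(1-1/x)\big((1+x)(1+1/x)\big)^{N+1}\gamma^2\Theta^{-1}.$$
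The substitution $x\mapsto1/x$ is $w\mapsto1-w$. Multiplying by $(\alpha\beta)^2(w(1-w))^{N+2}$ gives \eqref{opbethe}.
\end{proof}

The next lemma replaces the sum over all final configurations by a single configuration. It comes from setting the spin equal to the boundary parameter.

\begin{lemma}\label{ones}
We have $\displaystyle\frac{\langle\one|}{\gamma-1}=\frac{(-1)^N\alpha\beta}{2\beta-1}\,\langle\bullet|\,Z^{-1}p(1-\beta)$.
\end{lemma}

\begin{proof}
In $\mathbb L_{\bullet\sigma'}$ the intermediate states satisfy $n_0\leq n_1\leq\dots\leq n_N$. Summing over $n_0\geq0$ gives $\langle\bullet|T(0)=\langle\one|/(1-\eta)$. At $x=a$ the vector $|\omega_x^{1,a}\rangle$ equals $|0\rangle$, which forces all $n_i$ to vanish. Thus $\langle\bullet|U(a)=(1+a)^N\langle\bullet|$, and \eqref{UT0} gives
$$(1-a^2)(1+a)^N\langle\one|=(1-\eta)\,\eta\,\langle\bullet|\Theta P(a).$$
It remains to substitute $1+a=\beta^{-1}$, $1-a^2=(2\beta-1)/\beta^2$ and $p(1-\beta)=\alpha\beta(-\beta)^{N+2}P(a)$.
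\end{proof}

\section{The residue functional}\label{sec:res}

In this section we compute $\langle\bullet|f|\varnothing\rangle$ for every $f$ in the commuting family, and deduce Theorem \ref{A}.

\subsection{The Bethe algebra}
Let $n=N+2$ and $\nu_j=w_j-\frac12$. Write $e_m$ and $E_m$ for the elementary symmetric polynomials in $\nu_1,\dots,\nu_n$ and in $\nu_1^2,\dots,\nu_n^2$, respectively. Let $\cA$ be the quotient of $\C[e_1,\dots,e_n]$ in which $E_1,\dots,E_N$ and $e_n$ are set equal to their values at $(w_j)=(1,\dots,1,\alpha,\beta)$.

For $p(w)=\prod_j(w-w_j)$ we have $p(w)p(1-w)=\prod_j\big(\nu_j^2-(w-\frac12)^2\big)$. So the relations of $\cA$ say that $p(\frac12)=p_*(\frac12)$ and
$$p(w)p(1-w)=p_*(w)p_*(1-w)-(1-2w)^2z,\qquad\text{where }z=\tfrac14E_{N+1}+\mathrm{const}\in\cA .$$
The polynomials $\cE,\gamma,\Pi$ of \eqref{symm} define elements of $\cA$. Since $p(0)p(1)=-z$, the element $\gamma$ is invertible in $\cA[z^{-1}]$. By Theorem \ref{family}, $\cA[z^{-1}]$ acts on the space of configurations. The elements $z,\cE,\gamma,\Pi$ act as $Z$, $M$, $\eta^{-1}$, $(-1)^Np(1-\beta)$. Elements of $\cA[z^{-1}]$ can also be evaluated on admissible sets.

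For $\lambda\subset\{1,\dots,N\}$ put $e_\lambda=\prod_{m\in\lambda}e_m$ and $|\lambda|=\sum_{m\in\lambda}m$. The maximal value of $|\lambda|$ is $d=N(N+1)/2$, and it is attained only once.

\begin{lemma}\label{span}
The elements $\gamma^re_\lambda$ with $r\geq0$ span $\cA$.
\end{lemma}

\begin{proof}
For $m\leq N$ we have $e_m^2=E_m-2\sum_{i\geq1}(-1)^ie_{m-i}e_{m+i}$, and $E_m$ is a constant. Applied to a monomial, this rule produces monomials of lower degree, or of the same degree with a larger sum of squares of the indices. So repeated application terminates. As $e_n$ is a constant, every monomial is a combination of elements $e_{N+1}^re_\lambda$ of no larger degree. Finally $e_{N+1}-2\alpha\beta\gamma$ is a linear combination of $1,e_1,\dots,e_N$, and the claim follows by induction on the degree.
\end{proof}

\begin{lemma}\label{poly}
For $f\in\cA$, the sum $\sum_Wf/\Delta$ over admissible sets is a polynomial in $z$.
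\end{lemma}

\begin{proof}
The admissible sets are obtained from any one of them by changing an even number of signs of the $\nu_j$. The sum of $f(\nu)/\prod_{i<j}(\nu_i+\nu_j)$ over these sign changes is invariant under the Weyl group of type $D_n$. Its product with $\prod_{i<j}(\nu_i^2-\nu_j^2)$ is an anti-invariant polynomial. Hence the sum is an invariant polynomial, that is, a polynomial in $E_1,\dots,E_{N+1},e_n$.
\end{proof}

It follows that for $f\in\cA[z^{-1}]$ the integral
$$I(f)=\oint\sum_W\frac f\Delta\,\frac{dz}{2\pi\ii}$$
does not depend on the radius of the circle. Below, $[\gamma^m]$ extracts a coefficient of a Laurent series in $\eta=\gamma^{-1}$.

\begin{proposition}\label{residue}
There is a constant $C$ such that $I(f)=C\,[\gamma^{N-1}]\langle\bullet|f|\varnothing\rangle$ for all $f\in\cA[z^{-1}]$.
\end{proposition}

The leading terms of the relations of $\cA$ are those of the quantum cohomology ring of the Lagrangian Grassmannian \cite{KT03}. The degree count below is the one behind formulas of Vafa--Intriligator type \cite{ST97}.

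\begin{proof}
We first show that both functionals vanish on $\gamma^re_\lambda$, $r\in\Z$, unless $r=-1$ and $|\lambda|=d$.

The smallest non-negative current vector with configuration $\bullet$ is $(N,N-1,\dots,0)$, and reaching it takes $d$ jumps. The operator $e_\lambda$ makes at most $|\lambda|$ jumps. So $\langle\bullet|e_\lambda|\varnothing\rangle$ vanishes for $|\lambda|<d$ and is a multiple of $\gamma^N$ for $|\lambda|=d$. This multiple is not zero, by Lemma \ref{span} and because $\langle\bullet|M^d|\varnothing\rangle\neq0$.

For $r\geq0$ we have $I(\gamma^re_\lambda)=0$ by Lemma \ref{poly}. For $r<0$ let $|z|=\rho^{2N+2}\to\infty$. By \eqref{bethe}, one of the $\nu_j$ tends to $0$. The squares of the others are asymptotic to the $N+1$ distinct solutions $X$ of $(-X)^{N+1}=-4z$. Hence $|\nu_i+\nu_j|\asymp\rho$ for $i\neq j$, and
$$|\Delta|\asymp\rho^{d+N+1},\qquad|\gamma|\asymp\rho^{N+1},\qquad e_\lambda=O(\rho^{|\lambda|}).$$
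Therefore $I(\gamma^re_\lambda)=O(\rho^{|\lambda|-d+(r+1)(N+1)})$. This tends to zero unless $r=-1$ and $|\lambda|=d$.

By Lemma \ref{span} the proposition holds on $\cA[\gamma^{-1}]$. In $\cA/z\cA$ the element $E_{N+1}$ is also a constant, so the proof of that lemma shows that this quotient is finite-dimensional. Thus $\psi(\gamma)\in z\cA$ for some polynomial $\psi\neq0$, and every $f\in\cA[z^{-1}]$ can be written as $f_0/\psi(\gamma)^m$ with $f_0\in\cA$. Expand $\psi(\gamma)^{-m}$ in powers of $\gamma^{-1}$. The expansion converges uniformly on the admissible sets over a large circle, so the identity can be applied term by term.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
By continuity we may assume $\alpha+\beta\neq1$. Lemma \ref{ones} and Proposition \ref{residue} give a constant $C'$ such that
\begin{equation}\label{master}
I\big(z^{-1}\gamma^{N-k}\,\Pi f\big)=C'\,[\gamma^{k-1}]\,\frac{\langle\one|f|\varnothing\rangle}{\gamma-1}\qquad\text{for all }f\in\cA[z^{-1}],\ k\in\Z .
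\end{equation}
Note that $[\gamma^{k-1}]\frac{\gamma^J}{\gamma-1}$ equals $1$ if $J\geq k$ and $0$ otherwise.

To find $C'$, take $f=1$ and $k$ large and negative. The right side is $C'$. By Lemma \ref{poly}, the left side is the limit of $\sum_W\gamma^{N-k}\Pi/\Delta$ as $z\to0$. The roots have Puiseux expansions in $z$. Hence a set $W$ containing a root that tends to $0$ contributes $O(z^2)$ once $-k$ is large enough. By admissibility, any other $W$ tends to $(1,\dots,1,\alpha,\beta)$ or to $(1,\dots,1,1-\alpha,1-\beta)$. In both cases the limit of $\Delta$ is not zero, so only one set has that limit. In the second case $\Pi\to0$. In the first case
$$\gamma\to1,\qquad \Pi\to\beta^N(\alpha+\beta-1)(2\beta-1),\qquad\Delta\to(\alpha\beta)^N(\alpha+\beta-1).$$
Thus $C'=(2\beta-1)/\alpha^N$. Now apply \eqref{master} to $f=(t\cE)^m/m!$ and sum over $m$. The right sides add up to $C'\,\PP(J_t\geq k)$. \qed

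\section{Fredholm determinants and their limit}\label{sec:limit}

Here we write $\Sigma_k$ as a combination of two determinants and pass to the limit. We assume \eqref{scaling} with $u,v\neq0$. We also let $k$ be integers such that
$$s_N:=\frac{t-4k}{2\sqrt N}\to s .$$

\subsection{A determinantal form of the exact formula}
Substitute $w=\frac12+\frac\xi{2\sqrt N}$, and replace $z$ by $z\,u_N^2v_N^2/(4^{N+2}N)$. This does not change $dz/z$, and we keep the notation $\Sigma_k(z)$. Equation \eqref{bethe} becomes $z\Psi_N(\xi)=1$, where we set
$$\Psi_N(\xi)=\frac{\xi^2(1-\xi^2/N)^{-N}}{(1-\xi^2/u_N^2)(1-\xi^2/v_N^2)},\qquad \Phi_N(\xi)=e^{-\frac{t\xi}{2\sqrt N}}\Big(\frac{\sqrt N+\xi}{\sqrt N-\xi}\Big)^k .$$
Define $g_N,Q_N,\cB_N,R_N,b_N,\cK_N,C_{u,N},C_{v,N}$ as in Section \ref{sec:introlimit}, using $\Psi_N,\Phi_N,u_N,v_N$, and with $(1-v_N^2/N)^{-N}$ in place of $e^{v^2}$.

The function $\Psi$ is bounded on $\ii\R$ and has finitely many critical points. Fix $r_0>0$ so small that, for $0<|z|\leq r_0$, we have $|z\Psi|<\frac12$ on $\ii\R$ and all roots of $z\Psi=1$ are simple. Since $\Psi_N\to\Psi$ uniformly on $\ii\R$, we have $|z\Psi_N|<\frac23$ there for large $N$.

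\begin{proposition}\label{fredholm}
Let $0<|z|\leq r_0$ and suppose that the roots of $z\Psi_N=1$ are simple. Then
$$\Sigma_k(z)=\frac{e^{\frac{t}{4\sqrt N}g_N(0)+\cB_N}}{Q_N(\sqrt N)^{k}}\ \frac{C_{u,N}C_{v,N}}{Q_N(|u_N|)}\cdot\frac{\det(1+\cK_N)+\operatorname{sgn}(u_Nv_N)\det(1-\cK_N)}2 .$$
\end{proposition}

\begin{proof}
We omit the index $N$. The set $R$ consists of $n$ roots $\xi_1,\dots,\xi_n$. As $z\to0$ they tend to $(\xi_j^+)=(\sqrt N,\dots,\sqrt N,|u|,|v|)$.

\emph{Step 1: factorization.} Let $\tilde g(m)=m^{-1}\sum_j(e^{-m\xi_j^+}-e^{-m\xi_j})$ for $m>0$. By Frullani's integral, the Laplace transform of $\tilde g$ is the logarithm of $\prod_j\frac{\xi+\xi_j}{\xi+\xi_j^+}$. The product of the values of this rational function at $\xi$ and $-\xi$ is $1-z\Psi(\xi)$. So $\log(1-z\Psi(\ii r))$ is the Fourier transform of $\tilde g(|m|)$, and $\tilde g=g$. We conclude that
\begin{equation}\label{WH}
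Q(\xi)=\prod_j\frac{\xi+\xi_j}{\xi+\xi_j^+},\qquad g(0)=\sum_j(\xi_j-\xi_j^+),\qquad e^{2\cB}=\prod_j\frac{Q(\xi_j^+)}{Q(\xi_j)} .
\end{equation}
We have $Q(0)^2=1$, so $Q(0)=1$ by continuity in $z$. Hence the admissible sets are obtained from $R$ by negating a subset $S$ with $(-1)^{|S|}=\operatorname{sgn}(uv)$. For any $S\subset R$ let $A(S)$ be the value of $\frac{\alpha^N}{2\beta-1}e^{t\cE}\gamma^{N-k}\Pi/\Delta$ on the resulting set.

\emph{Step 2: the term $A(\emptyset)$.} Let $\alpha_+=\max(\alpha,1-\alpha)$, $\beta_+=\max(\beta,1-\beta)$ and $\delta_+=\alpha_++\beta_+-1$. On the set $R$, \eqref{WH} gives
$$\cE=\frac{g(0)}{4\sqrt N}+\frac{\alpha_+-\alpha+\beta_+-\beta}2,\qquad \gamma=\frac{\alpha_+\beta_+}{\alpha\beta}\,Q(\sqrt N).$$
Moreover $\prod_{i,j}\frac{\xi_i+\xi_j}{\xi_i^++\xi_j^+}=\prod_jQ(\xi_j)Q(\xi_j^+)$, and the factors with $i=j$ multiply to $Q(0)=1$. Taking the square root that is continuous in $z$, we get
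$$\Delta=(\alpha_+\beta_+)^N\,\delta_+\,Q(\sqrt N)^N\,Q(|u|)\,Q(|v|)\,e^{-\cB}.$$
Finally, $\prod_j(w_j+\beta_+-1)=\beta_+^N\delta_+(2\beta_+-1)Q(|v|)$. If $v>0$, this is $\Pi$. If $v<0$, its product with $\Pi$ is $p(\beta)p(1-\beta)=-(1-2\beta)^2zu^2v^2/(4^{N+2}N)$. Substituting these values shows that $A(\emptyset)$ is the product of the first two factors in the statement.

\emph{Step 3: the other terms.} Negating $S$ multiplies $1/\Delta$ by
$$(-1)^{\binom{|S|}2}\prod_{i\in S,\,j\notin S}\frac{\xi_j+\xi_i}{\xi_j-\xi_i}=\prod_{\substack{i<j\\ i,j\in S}}\Big(\frac{\xi_i-\xi_j}{\xi_i+\xi_j}\Big)^2\ \prod_{i\in S}\prod_{j\neq i}\frac{\xi_j+\xi_i}{\xi_j-\xi_i}.$$
Take the residue at $\xi_i$ in the identity $\prod_j\frac{\xi_j+\xi}{\xi_j-\xi}=\frac{Q(\xi)^2}{1-z\Psi(\xi)}\prod_j\frac{\xi_j^++\xi}{\xi_j^+-\xi}$. This gives
$$2\xi_i\prod_{j\neq i}\frac{\xi_j+\xi_i}{\xi_j-\xi_i}=Q(\xi_i)^2\,\frac{\Psi(\xi_i)}{\Psi'(\xi_i)}\prod_j\frac{\xi_j^++\xi_i}{\xi_j^+-\xi_i}.$$
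Negating one root $\xi$ multiplies $e^{t\cE}\gamma^{N-k}\Pi$ by $\Phi(\xi)\big(\frac{\sqrt N-\xi}{\sqrt N+\xi}\big)^N\frac{v-\xi}{v+\xi}$. By the Cauchy determinant formula,
$$\frac{A(S)}{A(\emptyset)}=\prod_{i\in S}\frac{b(\xi_i)}{2\xi_i}\prod_{\substack{i<j\\ i,j\in S}}\Big(\frac{\xi_i-\xi_j}{\xi_i+\xi_j}\Big)^2=\det(\cK|_{S\times S}).$$
Summing over the sets $S$ of the required parity finishes the proof.
\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{large}
There are $\rho_0,c_0,C>0$ such that the following holds for all large $N$ and $|z|=r_0$. Every $\xi\in R_N$ with $|\xi|\geq\rho_0$ is a simple root, and
$$\operatorname{Re}\xi\geq|\xi|/2,\qquad|b_N(\xi)|\leq Ce^{-c_0|\xi|^3}.$$
\end{lemma}

\begin{proof}
Below, $o(\cdot)$ refers to $\rho_0\to\infty$, uniformly in $N$. Put $\theta=\xi/\sqrt N$ and $1-\theta^2=e^{\delta+\ii\phi}$ with $|\phi|\leq\pi$. The equation $z\Psi_N(\xi)=1$ gives
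$$e^{N\delta}=\frac{r_0|\xi|^2}{|1-\xi^2/u_N^2|\,|1-\xi^2/v_N^2|}.$$
The right side is at least $|\xi|^{-3}$. If $\delta\geq0$, then both factors in the denominator are at least $1$, because $u_N^2,v_N^2\leq N$. In either case $N|\delta|\leq3\log|\xi|$. It follows that $\theta$ is bounded and $\delta=o(|\theta|^2)$. Hence
$$\theta=\theta_0(1+o(1)),\qquad\theta_0=\sqrt{1-e^{\ii\phi}},\qquad|\arg\theta_0|\leq\pi/4 .$$
This proves the bound on $\operatorname{Re}\xi$.

The distance from $\theta_0^2$ to $[0,1]$ is at least $|\theta_0|^2/2$. So $|u_N^2-\xi^2|$ is bounded below by a constant times $u_N^2+|\xi|^2$, and likewise for $v_N$. Thus the last three factors in \eqref{kernel} are bounded. It also follows that
$$\frac{\Psi_N'(\xi)}{\Psi_N(\xi)}=2\xi\Big(\frac1{1-\theta^2}+O(|\xi|^{-2})\Big)$$
is bounded away from zero, so the root is simple. The factor $Q_N(\xi)$ is bounded because $g_N$ is.

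It remains to bound $\Phi_N(\xi)=e^{kf(\theta)-s_N\xi}$, where $f(\theta)=\log\frac{1+\theta}{1-\theta}-2\theta$. Since $f'(\theta)=2\theta^2/(1-\theta^2)$, we have $\operatorname{Re}f(\theta)=\operatorname{Re}f(\theta_0)+o(|\theta|^3)$. For $0\leq\phi\leq\pi$,
$$\frac{d}{d\phi}\operatorname{Re}f(\theta_0)=\operatorname{Im}\theta_0=-\sqrt{2\sin\tfrac\phi2}\ \sin\tfrac{\pi-\phi}4,$$
and negative $\phi$ is symmetric. So $\operatorname{Re}f(\theta)$ is at most a negative constant times $|\theta|^3$. As $k\sim\tau N^{3/2}/2$, the lemma follows.
\end{proof}

\begin{theorem}\label{limit}
The series defining $\cD(z)$ converge absolutely, and $\Sigma_k(z)\to\cD(z)$ uniformly on $|z|=r_0$. Consequently $\PP(J_t\geq k)\to F_{u,v}(s;\tau)$, and this limit is an entire function of $s$.
\end{theorem}

\begin{proof}
The functions $\ell_N(r)=\log(1-z\Psi_N(\ii r))$ and their derivatives converge pointwise and are $O((1+r^2)^{-2})$ uniformly in large $N$. Hence $g_N\to g$ uniformly and in $L^2((1+m^2)dm)$. This gives the convergence of $\cB_N$, of $Q_N(|u_N|)$ and $Q_N(|v_N|)$, and of $Q_N$ on compact subsets of the right half-plane. Also $\Phi_N\to\Phi$ on compact sets. Since $\ell_N$ is even, $\log Q_N(\sqrt N)=\int\frac{\sqrt N\,\ell_N(r)}{N+r^2}\frac{dr}{2\pi}$. Therefore
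$$\frac{t\,g_N(0)}{4\sqrt N}-k\log Q_N(\sqrt N)=\frac{s_N}2g_N(0)+\frac k{N^{3/2}}\int_\R\frac{r^2\ell_N(r)}{1+r^2/N}\frac{dr}{2\pi}\ \longrightarrow\ \frac s2g(0)-\frac\tau2g''(0).$$
So the prefactor in Proposition \ref{fredholm} converges.

The roots are the zeros of $(1-\xi^2/N)^N(1-\xi^2/u_N^2)(1-\xi^2/v_N^2)-z\xi^2$. By Hurwitz's theorem, those in a bounded set are eventually simple and converge to the roots of $z\Psi=1$. None of the latter is imaginary. The polynomial equals $1$ at the origin and is $O(e^{2|\xi|^2})$. By Jensen's formula it has $O(\rho^2)$ zeros of modulus at most $\rho$, uniformly in $N$. With Lemma \ref{large}, this shows that $\sum_{\xi\in R_N}|b_N(\xi)|/\operatorname{Re}\xi$ is bounded and has uniformly small tails.

Writing $1/(\xi+\xi')=\int_0^\infty e^{-m\xi}e^{-m\xi'}dm$ and applying the Gram--Hadamard inequality, we get
\begin{equation}\label{gram}
|\det(\cK_N|_{S\times S})|\leq\prod_{\xi\in S}\frac{|b_N(\xi)|}{2\operatorname{Re}\xi}.
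\end{equation}
The determinants therefore converge term by term. The same bounds hold for $\cK$, locally uniformly in complex $s$. Theorem \ref{A} gives the last claim.
\end{proof}

\section{Tails and the stationary process}\label{sec:tails}

To finish the proof of Theorem \ref{B} we must show that $F_{u,v}$ tends to $0$ and $1$ at $\mp\infty$, and cover the case $u=0$ or $v=0$. We then prove Theorem \ref{Cthm}.

\subsection{Proof of Theorem \ref{B}}
Let $G(m,i)$ be the time of the $m$-th jump from site $i$ to site $i+1$. Then $G(m,i)-\max\{G(m,i-1),G(m-1,i+1)\}$ are independent exponential variables of rate $\rho_i$, where terms with indices out of range are $0$. Place these variables at the points $(m+i,m)$. Then $G(k,0)$ is the last passage time from $(1,1)$ to $(k,k)$ in the strip $\{(x,y):0\leq x-y\leq N\}$, and $\{J_t\geq k\}=\{G(k,0)\leq t\}$.

For integers $k\sim\tau N^{3/2}/2$ put $Y_N=(G(k,0)-4k)/(2\sqrt N)$. Theorem \ref{limit} gives $\PP(Y_N\leq s)\to F_{u,v}(s;\tau)$ when $u,v\neq0$. Taking $k=\lceil t/4-s\sqrt N/2\rceil$ gives $\PP(\chi_N\leq s)=\PP(Y_N\leq s+o(1))$, so it suffices to study $Y_N$.

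\emph{The limit $s\to-\infty$.} We use the following special case of \cite[Theorem 4.2(iii)]{BGZ21}. Consider independent exponential weights of rate $1$ on $\Z^2$. There are $C_0,C_1,c_1>0$ such that for all large $r$ and all $h>0$, with probability at least $1-C_1e^{-c_1h}$, some up-right path from $(0,0)$ to $(r,r)$ inside $\{0\leq x-y\leq C_0r^{2/3}\}$ has weight at least $4r-hr^{1/3}$.

Cut the segment from $(2,1)$ to $(k,k-1)$ into a bounded number of pieces of length $r\asymp N^{3/2}$ with $C_0r^{2/3}\leq N-2$, and concatenate such paths. This shows that $Y_N$ is tight from below.

\emph{The limit $s\to+\infty$.} The time $G(k,0)$ is stochastically decreasing in $\alpha$ and $\beta$, so we may assume $u<v<0$. Put $\Lambda=|u|+|v|+2$. In the strip $0\leq\operatorname{Re}\xi\leq\Lambda$, the functions $\Psi$ and $\Psi_N$ are uniformly bounded away from their two simple poles. Choose $r_0$ so small that for $0<|z|\leq r_0$ the strip contains exactly two roots $\xi_1,\xi_2$, one near each pole, and $|g(0)|\leq2$.

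The terms $A(\emptyset)$ and $A(\{\xi_1,\xi_2\})$ are then holomorphic in $|z|\leq r_0$. At $z=0$ they correspond to $(1,\dots,1,1-\alpha,1-\beta)$ and $(1,\dots,1,\alpha,\beta)$. As computed in the proof of Theorem \ref{A}, their values there are $0$ and $1$. So together they contribute exactly $1$ to the contour integral, for every large $N$ and hence in the limit. Every other term of $\cD(z)$ involves a root with $\operatorname{Re}\xi>\Lambda$, while the prefactor is $O(e^{(\Lambda-1)s})$. By \eqref{gram}, $F_{u,v}(s;\tau)=1+O(e^{-s})$.

\emph{The case $u=0$ or $v=0$.} Write the boundary weights as $\alpha^{-1}$ and $\beta^{-1}$ times fixed exponential variables. Then $Y_N$ is a convex non-decreasing function of
$$\big(\sqrt N(\alpha^{-1}-2),\ \sqrt N(\beta^{-1}-2)\big)\to(-2u,-2v).$$
If one of $u,v$ is infinite, we hold the corresponding rate fixed and vary only the other. The Lipschitz constant of this function on a box is bounded by a constant times its oscillation on a larger box. That oscillation is the difference of the values at two corners, and it is tight by the cases already proved. So changing $(u,v)$ by $\epsilon$ changes $Y_N$ by at most $\epsilon+o(1)$ times a tight random variable. Hence the laws $F_{u,v}$ extend weakly continuously to the axes, and $Y_N$ converges to the extension. \qed

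\subsection{Proof of Theorem \ref{Cthm}}\label{sec:stat}
Here $c=0$, so $U(0)$ does not depend on $\eta$. Let $|\one\rangle=\sum_\sigma|\sigma\rangle$ and $|\pi\rangle=U(0)|\one\rangle$. This vector has positive entries because $a\geq0$. Since $T(0)|\varnothing\rangle=|\one\rangle/(1-\eta)$, we have
$$|\pi\rangle=(1-\eta)\,\Theta|\varnothing\rangle=(1-\eta)\,\beta^2\gamma^2Z^{-1}|\varnothing\rangle .$$
The generator commutes with $\Theta$, so $M|\pi\rangle=U(0)\,(1-\eta)T(0)\,M|\varnothing\rangle$. At $\eta=1$ we have $(1-\eta)T(0)=|\one\rangle\langle\one|$ and $\langle\one|M=0$. Thus $|\pi\rangle$ is proportional to the stationary measure, in agreement with \cite{DEHP93}.

Apply \eqref{master} with $f=z^{-1}(t\cE)^m/m!$ and sum over $m$. Since $[\gamma^{k-1}]\frac{\gamma^{J-2}}{(\gamma-1)(1-\eta)}=(J-k-1)_+$, the stationary process satisfies
$$\oint\Sigma_k(z)\frac{dz}{2\pi\ii z^2}=\mu_N\,\EE(J_t-k-1)_+ ,$$
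with a constant $\mu_N$ that does not depend on $t$ or $k$. To find it, take $t=0$ and $k$ large and negative. As $\alpha=1$ and $\beta>\frac12$, every admissible set other than $R_N$ contains a root $w$ that tends to $0$ with $z$. By Step 2 of Proposition \ref{fredholm}, and since $\cB_N=O(z^2)$, we get $\Sigma_k(z)=Q_N(\sqrt N)^{-k-1}+O(z^2)$. Hence
$$\mu_N=\partial_z\log Q_N(\sqrt N)\big|_{z=0}\sim\mu/\sqrt N .$$
Theorem \ref{limit} now yields
$$\EE(s-\chi_N)_+\longrightarrow H(s):=\frac2\mu\oint\cD(z)\frac{dz}{2\pi\ii z^2}.$$
The functions on the left are convex and $H$ is differentiable, so $\PP(\chi_N\leq s)\to H'(s)$.

Since $H$ is finite, $\chi_N$ is tight from below. For small $r_0$, the real parts of all roots in $R$ exceed $|g(0)|/2$ by a positive constant. So by \eqref{gram} the terms of $\cD(z)$ with $S\neq\emptyset$ tend to zero as $s\to+\infty$. The term $S=\emptyset$ contributes $s+\mathrm{const}$ to $H(s)$, because $g(0)=\mu z+O(z^2)$. By convexity $H'(s)\to1$, so $H'$ is a distribution function. \qed

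\begin{thebibliography}{BBCS18}

\bibitem[BBCS18]{BBCS18} J. Baik, G. Barraquand, I. Corwin, T. Suidan, \emph{Pfaffian Schur processes and last passage percolation in a half-quadrant}, Ann. Probab. 46 (2018).

\bibitem[BLL26]{BLL26} J. Baik, Y. Liao, Z. Liu, \emph{Periodic KPZ fixed point with general initial conditions}, arXiv:2603.01964.

\bibitem[BL18]{BL18} J. Baik, Z. Liu, \emph{Fluctuations of TASEP on a ring in relaxation time scale}, Comm. Pure Appl. Math. 71 (2018).

\bibitem[BR01]{BR01} J. Baik, E. M. Rains, \emph{The asymptotics of monotone subsequences of involutions}, Duke Math. J. 109 (2001).

\bibitem[BLD25]{BLD25} G. Barraquand, P. Le Doussal, \emph{Large time cumulants of the KPZ equation on an interval}, arXiv:2504.18292.

\bibitem[BGZ21]{BGZ21} R. Basu, S. Ganguly, L. Zhang, \emph{Temporal correlation in last passage percolation with flat initial condition via Brownian comparison}, Comm. Math. Phys. 383 (2021).

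\bibitem[CDZ25]{CDZ25} A. A. Contreras Hip, S. Das, A. Zitridis, \emph{Fluctuation exponents of the open KPZ equation in the maximal current phase}, arXiv:2508.11094.

\bibitem[CN18]{CN18} N. Cramp\'e, R. I. Nepomechie, \emph{Equivalent T-Q relations and exact results for the open TASEP}, J. Stat. Mech. (2018).

\bibitem[Der07]{Der07} S. E. Derkachov, \emph{Factorization of the R-matrix. I}, J. Math. Sci. 143 (2007).

\bibitem[DEHP93]{DEHP93} B. Derrida, M. R. Evans, V. Hakim, V. Pasquier, \emph{Exact solution of a 1D asymmetric exclusion model using a matrix formulation}, J. Phys. A 26 (1993).

\bibitem[GK26]{GK26} S. Gavrilova, S. Korotkikh, \emph{Reflection equations and Littlewood identities for spin Hall-Littlewood and $q$-Whittaker functions}, arXiv:2610.36644.

\bibitem[dGE05]{dGE05} J. de Gier, F. H. L. Essler, \emph{Bethe ansatz solution of the asymmetric exclusion process with open boundaries}, Phys. Rev. Lett. 95 (2005).

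\bibitem[GP20]{GP20} U. Godreau, S. Prolhac, \emph{Spectral gaps of open TASEP in the maximal current phase}, J. Phys. A 53 (2020).

\bibitem[GP21]{GP21} U. Godreau, S. Prolhac, \emph{Riemann surface crossover for the spectral gaps of open TASEP}, J. Phys. A 54 (2021).

\bibitem[Joh00]{Joh00} K. Johansson, \emph{Shape fluctuations and random matrices}, Comm. Math. Phys. 209 (2000).

\bibitem[Kor24]{Kor24} S. Korotkikh, \emph{Representation theoretic interpretation and interpolation properties of inhomogeneous spin $q$-Whittaker polynomials}, Selecta Math. 30 (2024).

\bibitem[KT03]{KT03} A. Kresch, H. Tamvakis, \emph{Quantum cohomology of the Lagrangian Grassmannian}, J. Algebraic Geom. 12 (2003).

\bibitem[LM11]{LM11} A. Lazarescu, K. Mallick, \emph{An exact formula for the statistics of the current in the TASEP with open boundaries}, J. Phys. A 44 (2011).

\bibitem[LP14]{LP14} A. Lazarescu, V. Pasquier, \emph{Bethe Ansatz and Q-operator for the open ASEP}, J. Phys. A 47 (2014), arXiv:1403.6963.

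\bibitem[Pro16]{Pro16} S. Prolhac, \emph{Finite-time fluctuations for the totally asymmetric exclusion process}, Phys. R
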